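\documentclass{article}
\usepackage{geometry,amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{examp}[thm]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\AZ}{\mathcal{A}_{\Z}}
\newcommand{\AR}{\mathcal{A}_{\R}}
\newcommand{\mres}{\,\llcorner\,}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\d}{\mathrm{d}}

\title{The duality gap of Plateau's problem in high dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The least area spanned by an integral cycle is bounded below by a Kantorovich--Rubinstein-type supremum, which equals the least mass of a filling with real coefficients. It was recently proved that the two values are comparable in each fixed $\R^n$. We show that the constant cannot be independent of $n$: already for curves it is at least $c\log\log n$. It follows that the two values are comparable in a Banach space if and only if the space is finite-dimensional. Further, every infinite-dimensional Banach space contains a compactly supported cycle modulo $2$ of finite mass which is not the reduction of an integral cycle. The proof treats a nonorientable surface as a street network whose ambient distance is a concave function of its path distance. Linearizing this function by friction coefficients shows that a filling has to pay the same amount at every scale.
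\end{abstract}

\tableofcontents

\section{Introduction}
Plateau's problem asks for the least area spanned by a given boundary. In the setting of Federer and Fleming \cite{FF} the boundary is an integral $k$-cycle $T$ in $\R^n$. For $k=0$ the problem is an optimal assignment between the positive and the negative part of $T$, and the usual dualization of optimal transport can be imitated for every $k$. With $\M$ denoting mass, one starts from
\begin{align*}
\AZ(T)&=\inf\{\M(U)\mid U\text{ integer rectifiable},\ \partial U=T\}.\\
\intertext{Admitting real multiplicities gives a convex problem of Beckmann type,}
\AZ(T)\geq\AR(T)&=\inf\{\M(U)\mid U\text{ normal},\ \partial U=T\}.\\
\intertext{A smooth $k$-form $\varphi$ serves as multiplier for the boundary constraint, so that}
\AR(T)&=\inf_U\sup_\varphi\ \M(U)+\langle T,\varphi\rangle-\langle U,\d\varphi\rangle.\\
\intertext{The Hahn--Banach theorem allows us to eliminate $U$ (see \cite{Fe74,BM}). What remains is the Kantorovich--Rubinstein formula}
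\AR(T)&=\sup\{\langle T,\varphi\rangle\mid\d\varphi\text{ has comass at most }1\}.
\end{align*}
Only the first step loses anything. This article is about the size of that loss when the ambient dimension is large or infinite.

The rest of this section introduces the duality gap and the street networks used to estimate it, states the results, and fixes notation. In Section~\ref{sec:friction} we bound the least area from below in terms of friction coefficients. In Section~\ref{sec:networks} we construct the networks, and in Section~\ref{sec:gap} we combine the two.

\subsection{The duality gap}
Currents in a Banach space $E$ are understood in the sense of Ambrosio and Kirchheim \cite{AK}. The definitions of $\AZ$ and $\AR$ as infima then carry over unchanged.

\begin{defin}[Duality gap]
The \textbf{duality gap} of $E$ in dimension $k$ is
\[
\Gamma_k(E)=\sup_T\frac{\AZ(T)}{\AR(T)},
\]
where $T$ ranges over the nonzero boundaries of compactly supported integral $(k+1)$-currents in $E$.
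\end{defin}

Since $\AR(T)\leq\AZ(2T)/2$, the gap is large as soon as $2T$ is much cheaper to span than $T$.

One has $\Gamma_k(\R^n)=1$ for $k=0$ and $k=n-2$ \cite{Fe74}. L.\,C.~Young \cite{YoL} found a curve in $\R^4$ with $\AZ(2T)<2\AZ(T)$, and Morgan \cite{Mo} and White \cite{Wh} gave examples for higher multiples. Whether the gap is finite was asked in \cite[Problem 1.13]{Br}. R.~Young \cite{YoR} proved $\AZ(T)\leq C\AZ(\nu T)$ with $C$ depending on $\nu$, $k$ and $n$. He also showed that every cycle modulo $\nu$ in $\R^n$ lifts to an integral cycle of comparable mass, and that the multiples of $\nu$ form a closed subgroup of the integral flat chains. Finally, the recent preprint \cite{NI} proves
\begin{equation}\label{eq:known}
\Gamma_k(\R^n)<\infty\qquad\text{for all }k,n.
\end{equation}

These theorems concern a fixed $\R^n$. Other filling estimates do not depend on the ambient dimension. For instance, the isoperimetric inequality holds in all Banach spaces with a constant depending only on $k$ \cite{We}, and currents modulo $\nu$ have been developed in that generality \cite{AKa,AW}. This raises the questions whether $\Gamma_k(\R^n)$ stays bounded as $n\to\infty$, and whether the results of \cite{YoR,NI} hold in Hilbert space. To our knowledge both questions were open, and for fixed $k$ no lower bound tending to infinity with $n$ was known. We answer both in the negative.

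\subsection{Street networks and friction coefficients}
Our terminology is modelled on the treatment of urban planning by Lohmann, Schmitzer and Wirth \cite{LSW}. They replace a concave transportation cost by a family of linear costs, whose slopes are called friction coefficients. For frozen friction they then compare the Beckmann cost of a flux with the path metric of a street network. Our estimate resembles these two steps, though it uses none of their theorems. The main difference is that our concave function acts on distances along the network instead of amounts of mass.

\begin{defin}[Street network, Beckmann cost]
A \textbf{street network of range $g$} is a pair $(X,\Theta)$, where
\begin{itemize}
\item $X$ is a finite connected two-dimensional cell complex in which every closed edge path with at most $g$ edges is null-homologous over $\Z$,
\item $\Theta$ is a cellular $1$-cycle in $X$ with integer coefficients.
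\end{itemize}
We write $V$ for the vertex set and $d$ for the edge path metric on $V$. The \textbf{Beckmann cost} of the network is
\[
B(X,\Theta)=\min\Big\{\sum_e|F_e|\ \Big|\ F\in\Theta+\partial C_2(X;\Z)\Big\}.
\]
\end{defin}

\begin{defin}[Transportation cost, friction coefficient, placement]
A \textbf{transportation cost} is a continuous, concave, strictly increasing function $\tau:[0,\infty)\to[0,\infty)$ with $\tau(0)=0$ which is $C^1$ on $(0,\infty)$. Its \textbf{friction coefficient} at distance $s$ is $b(s)=\tau'(s)$.

A \textbf{$\tau$-placement} of a street network of range $g$ is a map $\Phi:V\to E$ with
\[
\|\Phi(x)-\Phi(y)\|\leq1\ \text{ for adjacent }x,y,\qquad
\|\Phi(x)-\Phi(y)\|\geq\tau(d(x,y)\wedge g)\ \text{ for all }x,y.
\]
Replacing each edge of $\Theta$ by the segment between the images of its endpoints gives a polygonal cycle $\Phi_\#\Theta$ in $E$.
\end{defin}

\subsection{Summary of results}
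We prove
\begin{itemize}
\item a lower bound for the duality gap of $\R^n$ and $\ell_p^n$ which tends to infinity with $n$ (Theorem~\ref{thm:growth}),
\item a characterization of the Banach spaces with finite duality gap (Theorem~\ref{thm:banach}), and
\item the failure of the lifting and closure theorems modulo $2$ in every infinite-dimensional Banach space (Theorem~\ref{thm:lift}).
\end{itemize}

\begin{thm}[Growth of the duality gap]\label{thm:growth}
Let $k\geq1$. There is $c>0$ such that for all sufficiently large $n$ there is a nonzero polyhedral integral $k$-cycle $T$ in $\R^n$ with
\[
\AZ(T)\geq c\,(\log\log n)\,\AZ(2T).
\]
In particular $\Gamma_k(\R^n)\geq c\log\log n$. In $\ell_p^n$ with $1\leq p<2$ the same holds with $(\log n)^{1/p-1/2}$ in place of $\log\log n$ and with $c=c(k,p)$.
\end{thm}

\begin{thm}[Banach spaces with finite duality gap]\label{thm:banach}
Let $k\geq1$ and let $E$ be a Banach space of dimension greater than $k$. Then $\Gamma_k(E)<\infty$ if and only if $\dim E<\infty$. If $\dim E=\infty$, then even $\AZ(T)/\AZ(2T)$ is unbounded.
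\end{thm}

The ``if'' part is \eqref{eq:known}; our contribution is the converse. For the next statement let $\mathcal F_1(E)$ be the group of integral flat $1$-chains, that is, of sums $Y+\partial Z$ with $Y,Z$ integer rectifiable, equipped with the flat distance.

\begin{thm}[A cycle modulo $2$ without integral lift]\label{thm:lift}
Every infinite-dimensional Banach space $E$ contains a compactly supported integer rectifiable $2$-current $R$ of finite mass with the following properties.
\begin{enumerate}
\item[(a)] $\partial R$ lies in the closure of $2\mathcal F_1(E)$, so $R$ is a cycle modulo $2$.
\item[(b)] There is no integer rectifiable $U$ of finite mass with $\partial(R-2U)=0$.
\item[(c)] $\partial R\notin2\mathcal F_1(E)$. In particular, $2\mathcal F_1(E)$ is not closed.
\end{enumerate}
\end{thm}

Table~\ref{tab} collects what is now known. We prove no upper bounds, and the true order of growth of $\Gamma_k(\R^n)$ remains open.

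\begin{table}[h]
\centering
\begin{tabular}{|l|l|l|}
\hline
space & duality gap for fixed $k\geq1$ & reference\\
\hline\hline
finite-dimensional & finite & \cite{NI}\\
$\R^n$, $n\to\infty$ & at least $c\log\log n$ & Theorem~\ref{thm:growth}\\
$\ell_p^n$, $1\leq p<2$, $n\to\infty$ & at least $c(\log n)^{1/p-1/2}$ & Theorem~\ref{thm:growth}\\
infinite-dimensional & infinite & Theorem~\ref{thm:banach}\\
\hline
\end{tabular}
\caption{The duality gap and the ambient dimension.}\label{tab}
\end{table}

All three theorems follow from the next two. The first holds for every network in every Banach space.

\begin{thm}[Least area estimate by friction coefficients]\label{thm:friction}
Let $\Phi:V\to E$ be a $\tau$-placement of a street network $(X,\Theta)$ of range $g$, and assume $t_*=\tau(g/3)/3>1$. Let $U$ be an integer rectifiable $2$-current such that $\partial U-\Phi_\#\Theta$ is supported in a compact set at distance greater than $t_*$ from $\Phi(V)$. Then
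\[
\M(U)\geq\frac{B(X,\Theta)}{18}\int_{\tau^{-1}(3)}^{g/3}b(s)^2\,\d s.
\]
\end{thm}

\begin{thm}[Existence of networks]\label{thm:network}
There is an absolute constant $C$ such that for every sufficiently large integer $g$ there is a street network $(X,\Theta)$ of range $g$, with $X$ a closed surface made of $K\geq g^2$ oriented twelve-sided faces, for which the following holds.
\begin{enumerate}
\item[(a)] The boundary of the sum of all faces is $2\Theta$.
\item[(b)] $B(X,\Theta)\geq K/12$.
\item[(c)] For every $p\in[1,2]$ there is a $\tau_p$-placement $\Phi$ in $\ell_p^n$, where $\tau_p(s)=(10^{-4}s)^{1/p}$ and $n\leq e^{Cg^2}$. It satisfies $\|\Phi(x)\|^p\leq K/g$ for all $x\in V$.
\end{enumerate}
\end{thm}

By (a), the cycle $2\Phi_\#\Theta$ spans area $O(K)$. For $p=2$ the square of the friction coefficient is proportional to $1/s$, so by (b) and Theorem~\ref{thm:friction} the cycle $\Phi_\#\Theta$ needs area of order at least $K\log g$.

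Properties (b) and (c) pull in opposite directions. The natural source of (b) is an expander, and expanders have no placements as in (c). We reconcile them by passing to the homology cover modulo $3$ of a nonorientable expander. The cover can be placed in Hilbert space, and because $3$ is odd it retains (b).

Several ingredients come from earlier work. The cycle $\Theta$ plays the role of the rings on the Klein bottle in \cite{YoL}, and the relation between nonorientability and expansion of the orientation cover is discussed in \cite{YoR}. Slicing a filling by a distance function is a standard device \cite{Gr}. Homology covers of \emph{graphs} were embedded in Hilbert space by Arzhantseva, Guentner and \v Spakula \cite{AGS}; see also \cite{Os}, and \cite{Kh} for other moduli. There each edge supplies a cocycle. This fails on a surface, and we use closed walks instead. Lemma~\ref{lem:round} is related to the rounding of unique games on expanders \cite{UG}. Lemma~\ref{lem:baumslag} is a quantitative form of a lemma of Baumslag \cite{Ba}, cf.\ \cite{LM}.

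\subsection{Notation and definitions}\label{sec:notation}
We use the following notation and known facts.
\begin{itemize}
\item $s\wedge t=\min\{s,t\}$, $\Z_3=\Z/3\Z$, and $\omega=e^{2\pi i/3}$. The letters $c,C$ denote positive constants which may change from line to line and depend at most on $k$ and $p$.
\item Integer rectifiable currents have finite mass. Push-forward by a $1$-Lipschitz map does not increase mass. In a finite-dimensional normed space the compactly supported integral currents are those of Federer and Fleming, and the mass of a one-dimensional one is its length counted with multiplicity \cite{AK}.
\item \emph{Slicing} \cite[Thms.\,5.6, 5.7]{AK}. The slices $U_y$ of an integral current $U$ by a Lipschitz map $(f_1,\dots,f_j)$ are integral currents for almost every $y\in\R^j$. They satisfy $\partial U_y=\pm(\partial U)_y$ and $\int\M(U_y)\,\d y\leq\prod_i\operatorname{Lip}(f_i)\,\M(U)$. For $j=1$ one has $U_t=\partial(U\mres\{f_1<t\})-(\partial U)\mres\{f_1<t\}$.
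\item \emph{Decomposition} \cite[4.2.25]{Fe69}. An integral $1$-cycle in $\R^m$ is a countable sum of Lipschitz loops in its support, without cancellation. Hence, for any norm, its mass is the sum of their lengths.
\item \emph{Homology} \cite[5.11]{FF}. For open $\Omega\subset\R^m$, the homology of compactly supported integral currents in $\Omega$ is the singular homology with integer coefficients.
\item \emph{Dvoretzky's theorem} \cite{Dv}. If $\dim E=\infty$, then for each $m$ there is a linear $\iota:\R^m\to E$ with $|z|/2\leq\|\iota z\|\leq|z|$.
\item \emph{Ramanujan graphs} \cite{LPS}. For every large prime $q\equiv1\pmod{20}$ the group $\mathrm{PSL}_2(\mathbb F_q)$ has three generators with the following properties. No nonempty reduced word of length less than $2\log_5q$ in them is trivial. The simple random walk operator of the $6$-regular Cayley graph has norm at most $\lambda=\sqrt5/3<3/4$ on functions of mean zero.
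\end{itemize}

\section{Least area estimate using friction coefficients}\label{sec:friction}
This section proves Theorem~\ref{thm:friction}. We write $T=\Phi_\#\Theta$ and
\[
\delta(z)=\min_{x\in V}\|z-\Phi(x)\|,\qquad\Omega=\{\delta<t_*\}.
\]
Note that $T$ is supported in $\{\delta\leq1/2\}$. In Section~\ref{sec:shadow} we show that a flux at distance $\tau(s)/3$ from the network pays at least the Beckmann cost with friction $b(s)/6$. In Section~\ref{sec:integrate} we apply this to the slices of a filling.

\subsection{From ambient fluxes to network fluxes}\label{sec:shadow}
Here we assume $\dim E<\infty$. For each $z\in E$ let $v(z)\in V$ be a vertex attaining the minimum in $\delta(z)$. As $\Phi$ is injective, $v(\Phi(x))=x$.

\begin{lem}[Projection onto the network]\label{lem:shadow}
There is a homomorphism $\rho:H_1(\Omega;\Z)\to H_1(X;\Z)$ with $\rho[T]=[\Theta]$ and the following property. Suppose a loop in $\Omega$ is cut at points $z_0,\dots,z_m=z_0$ into arcs of length at most $t_*$. Then $\rho$ maps its class to the class of a closed edge path which joins $v(z_0),\dots,v(z_m)$ by shortest paths.
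\end{lem}
\begin{proof}
If $z,z'\in\Omega$ and $\|z-z'\|\leq t_*$, then
\[
\tau\big(d(v(z),v(z'))\wedge g\big)\leq\delta(z)+\|z-z'\|+\delta(z')<\tau(g/3),
\]
so $d(v(z),v(z'))<g/3$. The homology of $\Omega$ can be computed with singular simplices of diameter at most $t_*$. Map a point $z$ to $v(z)$, and map such a $1$-simplex from $z$ to $z'$ to a shortest edge path from $v(z)$ to $v(z')$. This commutes with $\partial$. The boundary of such a $2$-simplex goes to a cycle given by a closed path with at most $g$ edges, which is null-homologous. We obtain $\rho$, and for the same reason it does not depend on the choice of shortest paths. Each segment of $T$ has length at most $1<t_*$ and is sent to its own edge, so $\rho[T]=[\Theta]$.
\end{proof}

\begin{prop}[Beckmann estimate for frozen friction]\label{prop:beckmann}
Let $\tau^{-1}(3)<s<g/3$ and $t=\tau(s)/3$. If $F$ is an integral $1$-cycle supported in $\{\delta\leq t\}$ and homologous to $T$ in $\Omega$, then
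\[
\M(F)\geq\tfrac16\,b(s)\,B(X,\Theta).
\]
\end{prop}
\begin{proof}
Decompose $F$ into loops of lengths $\ell_i$ with $\sum_i\ell_i=\M(F)$. Cone off each loop shorter than $(t_*-t)/2$ from one of its points. These cones lie in a compact subset of $\Omega$ and have summable masses. Hence $F$ is homologous in $\Omega$ to the sum of the finitely many remaining loops.

A loop with $\ell_i\leq t$ is a single arc in the sense of Lemma~\ref{lem:shadow}, so $\rho$ maps it to zero. Cut each longer loop into at most $2\ell_i/t$ arcs of length at most $t$. The endpoints $z,z'$ of an arc satisfy
\[
\tau\big(d(v(z),v(z'))\wedge g\big)\leq3t=\tau(s),
\]
and therefore $d(v(z),v(z'))\leq s$. Thus $[\Theta]=\rho[F]$ is represented by a cellular cycle with at most
\[
\sum_i\frac{2\ell_i}{t}\,s=\frac{6s}{\tau(s)}\,\M(F)
\]
edges, counted with multiplicity. By concavity $\tau(s)\geq b(s)s$, and the claim follows.
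\end{proof}

\subsection{Integration over the friction coefficients}\label{sec:integrate}
\begin{proof}[Proof of Theorem~\ref{thm:friction}]
\underline{Reduction to finite dimension:}
Let $S$ be a compact set as in the statement. For each pair of vertices $x,y$ choose a linear functional of norm one which is norming for $\Phi(x)-\Phi(y)$. By compactness, finitely many further functionals of norm one suffice to ensure that for all $z\in S$ and $x\in V$ one of them exceeds $t_*$ at $z-\Phi(x)$. Together they define a $1$-Lipschitz linear map $\Psi:E\to\ell_\infty^m$. The map $\Psi\circ\Phi$ is again a $\tau$-placement, $\Psi_\#U$ satisfies the hypothesis with $\Psi(S)$ in place of $S$, and $\M(\Psi_\#U)\leq\M(U)$. So we may assume $\dim E<\infty$.

\underline{Slicing:}
In a neighbourhood of $\{\delta\leq t_*\}$ we have $\partial U=T$, so there $U$ can be sliced by $\delta$ as an integral current. For almost every $t\in(1,t_*)$,
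\[
F_t=T-\partial(U\mres\{\delta<t\})
\]
is an integral cycle supported in $\{\delta=t\}$, and $\int_1^{t_*}\M(F_t)\,\d t\leq\M(U)$. By its definition $F_t$ is homologous to $T$ in $\Omega$. We apply Proposition~\ref{prop:beckmann} and substitute $t=\tau(s)/3$, $\d t=b(s)\,\d s/3$, to obtain
\[
\M(U)\geq\int_{\tau^{-1}(3)}^{g/3}\frac{b(s)B(X,\Theta)}{6}\cdot\frac{b(s)}3\,\d s.\qedhere
\]
\end{proof}

\begin{examp}[Power costs]\label{ex:power}
Let $p\in[1,2]$ and $\tau=\tau_p/2$. Then $\tau^{-1}(3)=6^p10^4$, and $b(s)^2$ is a constant multiple of $s^{2/p-2}$. For large $g$ the integral in Theorem~\ref{thm:friction} is therefore at least $cI_p(g)$, where
\[
I_2(g)=\log g,\qquad I_p(g)=g^{2/p-1}\quad\text{for }p<2.
\]
For powers $s^\alpha$ with $\alpha<1/2$ the integral stays bounded as $g\to\infty$. The Euclidean case is thus exactly the borderline.
\end{examp}

\section{Street networks from nonorientable expanders}\label{sec:networks}
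This section proves Theorem~\ref{thm:network}. We construct a surface $X_0$ in Section~\ref{sec:base}, define $X$ as a cover of it in Section~\ref{sec:cover}, and place $X$ in $\ell_p^n$ in Section~\ref{sec:place}. Throughout, $g$ is a large integer.

\subsection{The base surface}\label{sec:base}
Let $\mathsf F$ and $\mathsf F'$ be free groups on $a_1,a_2,a_3$ and $a_1',a_2',a_3'$. Set $w=a_1^2a_2^2a_3^2$ and let $w'$ be the corresponding word in $\mathsf F'$. The presentation complex $\Sigma$ of
\[
\Pi=\langle a_1,a_2,a_3,a_1',a_2',a_3'\mid w=w'\rangle
\]
is the closed nonorientable surface of Euler characteristic $-4$, and all six generators are one-sided loops.

We equip $\Sigma$ with the \emph{dual} cell structure. It has one vertex, six edges and one twelve-sided face. Each edge is crossed by one generator. As that generator is one-sided, the edge occurs twice with the same orientation in the boundary of the face. We orient the edges so that both occurrences are positive.

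Every finite cover of $\Sigma$ inherits these cells and orientations. Its \textbf{dual graph} has the faces as vertices and is $12$-regular. We write $e=ff'$ if the edge $e$ separates the faces $f$ and $f'$. For any cellular $2$-chain $Q=\sum_fQ_ff$ the choice of orientations gives
\begin{equation}\label{eq:boundary}
(\partial Q)_e=Q_f+Q_{f'}\qquad\text{for }e=ff'.
\end{equation}

\begin{lem}[Separation of short words]\label{lem:baumslag}
Let $m\geq1$ and $r=m+2$. Define $\phi:\Pi\to\mathsf F$ by $\phi(a_i)=a_i$ and $\phi(a_i')=w^ra_iw^{-r}$. Then $\phi(\gamma)\neq1$ for every $\gamma\neq1$ of word length at most $m$.
\end{lem}
\begin{proof}
Write $\gamma$ as an alternating product of reduced words in $\mathsf F$ and $\mathsf F'$. A factor which is a power of $w$ or $w'$ can be rewritten in the other alphabet and merged with its neighbours, without increasing the length. After also permuting cyclically, there are two cases. Either $\gamma$ is conjugate into $\mathsf F$ or $\mathsf F'$, where $\phi$ is injective. Or $\phi(\gamma)$ is conjugate to
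\[
\psi=u_1w^ru_2w^{-r}\cdots u_{2l-1}w^ru_{2l}w^{-r},\qquad l\geq1,\quad u_j\in\mathsf F\setminus\langle w\rangle,\quad|u_j|\leq m.
\]

Let $\mathsf F$ act on infinite reduced words, and put $\xi_\pm=w^{\pm1}w^{\pm1}\cdots$. Let $\mathcal U$ consist of the words which share their first $2m+6$ letters with $\xi_+$ or $\xi_-$. Let $\mathcal V$ consist of those which share their first $m+6$ letters with neither. Multiplying a word of $\mathcal V$ by $w^{\pm r}$ cancels fewer than $m+6$ letters, so $w^{\pm r}\mathcal V\subset\mathcal U$.

Next, every word of $u_j\mathcal U$ shares its first $m+6$ letters with $u_j\xi$ for some $\xi\in\{\xi_+,\xi_-\}$. Suppose $u_j\xi$ shared these letters with $\xi'\in\{\xi_+,\xi_-\}$. Both words are $6$-periodic from position $m+1$ on, so $u_j\xi=\xi'$. As $w$ is a positive word, $\xi'=\xi$. As $w$ is not a proper power, the stabilizer of $\xi$ is $\langle w\rangle$, which contradicts the choice of $u_j$. Hence $u_j\mathcal U\subset\mathcal V$.

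It follows that $\psi\mathcal V\subset u_1\mathcal U$. The words of $u_1\mathcal U$ have at most two different prefixes of length $m+6$, while those of $\mathcal V$ have more. So $\psi\neq1$.
\end{proof}

\begin{prop}[Nonorientable expanders]\label{prop:base}
There is a connected finite cover $X_0$ of $\Sigma$ with $N$ faces, $e^g\leq N\leq e^{Cg^2}$, such that
\begin{enumerate}
\item[(a)] every closed path with at most $g$ edges, in the $1$-skeleton or in the dual graph, is null-homotopic,
\item[(b)] the simple random walk matrix $P$ of the dual graph has norm at most $\lambda$ on functions of mean zero.
\end{enumerate}
\end{prop}
\begin{proof}
Take $m=12g$ and $\phi,r$ as in Lemma~\ref{lem:baumslag}. Elements of length at most $m$ have images of length at most $m'=m(12r+1)$. By the prime number theorem for progressions there is a prime $q\equiv1\pmod{20}$ with $5^{m'}<q\leq2\cdot5^{m'}$. Compose $\phi$ with the map from $\mathsf F$ onto $G=\mathrm{PSL}_2(\mathbb F_q)$ given by the generators from Section~\ref{sec:notation}. The kernel contains no nontrivial element of length at most $m$. Let $X_0$ be the corresponding cover. Then $N=|G|$ obeys the stated bounds.

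The dual graph is the Cayley graph of $G$ for the images of the six generators, so its closed paths of length at most $m$ are null-homotopic. Twelve faces meet at each vertex. Hence a closed path with at most $g$ edges in the $1$-skeleton is freely homotopic to a closed dual path of length at most $m$. This proves (a).

Finally, $P$ is the average of the walk operator of the Ramanujan graph and of its conjugate under translation by $w^r$. This proves (b).
\end{proof}

In particular the dual graph has no loops or multiple edges. For a complex function $u$ on the faces of $X_0$ with mean $\langle u\rangle$, property (b) and $12(1-\lambda)>3$ give
\begin{equation}\label{eq:gap}
\sum_{e=ff'}|u_f-u_{f'}|^2\geq3\|u-\langle u\rangle\|^2,\qquad\sum_{e=ff'}|u_f+u_{f'}|^2\geq3\|u\|^2.
\end{equation}
Here each edge is counted once and $\|u\|^2=\sum_f|u_f|^2$.

\subsection{The homology cover}\label{sec:cover}
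Let $X\to X_0$ be the regular cover with deck group $H=H_1(X_0;\Z_3)$, and let $\Theta$ be the sum of all oriented edges of $X$. By \eqref{eq:boundary} the sum of all faces has boundary $2\Theta$. So $\Theta$ is a cycle and Theorem~\ref{thm:network}(a) holds.

Null-homotopies lift to covers, so $(X,\Theta)$ is a street network of range $g$. Since $X_0$ has Euler characteristic $-4N$, we have $|H|\geq3^{4N}$. The number of faces of $X$ therefore satisfies
\begin{equation}\label{eq:K}
K=N|H|\geq gN\geq g^2.
\end{equation}

We will twice use the map $h:\mathbb C\to\mathbb C$ which triples the argument, $h(re^{i\theta})=re^{3i\theta}$. It is $3$-Lipschitz and odd, preserves the modulus, commutes with complex conjugation, and satisfies $h(\omega z)=h(z)$.

\begin{prop}[Beckmann cost of the cover]\label{prop:heavy}
We have $B(X,\Theta)\geq K/12$.
\end{prop}
\begin{proof}
We first show that every complex function $u$ on the faces of $X$ satisfies
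\begin{equation}\label{eq:bip}
\sum_{e=ff'}|u_f+u_{f'}|^2\geq\tfrac13\|u\|^2.
\end{equation}
Both sides are $H$-invariant Hermitian forms and $H$ is abelian. So it suffices to treat a function which transforms under a character of $H$. The character takes values in $\{1,\omega,\omega^2\}$, hence $h\circ u$ is $H$-invariant and descends to $X_0$. The second inequality in \eqref{eq:gap} and the properties of $h$ yield
\[
9\sum_{e=ff'}|u_f+u_{f'}|^2\geq\sum_{e=ff'}|h(u_f)+h(u_{f'})|^2\geq3\|h\circ u\|^2=3\|u\|^2.
\]

Now let $Q$ be an integral $2$-chain in $X$. Put $u_f=1$ if $Q_f\geq1$ and $u_f=-1$ otherwise. By \eqref{eq:bip} at least $K/12$ edges $e=ff'$ have $u_f=u_{f'}$. On each of them the integer $(\Theta-\partial Q)_e=1-Q_f-Q_{f'}$ is nonzero.
\end{proof}

\begin{rem}[Choice of the modulus]
The homology cover modulo $2$ would not do. It is orientable, its dual graph is bipartite, and $\Theta$ bounds the sum of the faces in one class. Its Beckmann cost is zero.
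\end{rem}

To describe the metric of $X$, fix a vertex $x_0\in V$. For $x\in V$ let $\sigma_x\in C_1(X_0;\Z_3)$ be the projection of an edge path from $x_0$ to $x$. By the definition of $X$ it is well defined up to boundaries. For $\sigma\in C_1(X_0;\Z_3)$ set
\[
|\sigma|_*=\min_{Q\in C_2(X_0;\Z_3)}\#\{e\mid\sigma_e\neq(\partial Q)_e\}.
\]

\begin{lem}[Path metric of the cover]\label{lem:metric}
For all $x,y\in V$ we have $|\sigma_y-\sigma_x|_*\geq d(x,y)\wedge g$.
\end{lem}
\begin{proof}
Suppose $\sigma_y-\sigma_x$ is homologous to a chain $\sigma$ with fewer than $g$ edges. Every simple cycle in the support of $\sigma$ is null-homologous by Proposition~\ref{prop:base}(a). Subtracting multiples of such cycles, we can shrink the support to a forest.

The boundary of $\sigma$ is the difference of the projections of $y$ and $x$. A chain in a forest is determined by its boundary, so $\sigma$ is the simple path between these projections, or zero if they coincide. Its lift starting at $x$ ends at $y$, because it differs from the projection of a path from $x$ to $y$ by a loop which is trivial in $H$. Hence $d(x,y)$ is at most the number of edges of $\sigma$.
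\end{proof}

\subsection{Placement by closed walks}\label{sec:place}
We will separate the vertices of $X$ by cocycles on $X_0$ which come from closed walks in the dual graph. Their effect on a chain $\sigma\in C_1(X_0;\Z_3)$ is governed by the complex symmetric matrix
\[
M_\sigma(f,f')=\begin{cases}\omega^{\sigma_e}/12&\text{if }e=ff'\text{ is an edge},\\0&\text{otherwise}.\end{cases}
\]
Its entries have the same moduli as those of $P$, so its operator norm satisfies $\|M_\sigma\|\leq1$.

\begin{lem}[Spectral bound for the distance to boundaries]\label{lem:round}
We have $|\sigma|_*\leq2000\,N(1-\|M_\sigma\|)$.
\end{lem}
\begin{proof}
Regard $\mathbb C^N$ as a real Euclidean space. The quadratic form $u\mapsto\operatorname{Re}(u^\top M_\sigma u)$ belongs to the symmetric operator $u\mapsto\overline{M_\sigma u}$, and it changes sign under $u\mapsto iu$. Hence there is $u$ with $\|u\|^2=N$ at which it equals $N\|M_\sigma\|$. For this $u$,
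\[
\mathcal E:=\sum_{e=ff'}|u_f-\omega^{-\sigma_e}\overline{u_{f'}}|^2=12N(1-\|M_\sigma\|).
\]

The function $\zeta=h\circ u$ satisfies $\|\zeta\|^2=N$ and $\sum_{e=ff'}|\zeta_f-\overline{\zeta_{f'}}|^2\leq9\mathcal E$. Apply the first inequality in \eqref{eq:gap} to $\operatorname{Re}\zeta$ and the second to $\operatorname{Im}\zeta$. This gives $\|\zeta-\mu\|^2\leq3\mathcal E$ for the real constant $\mu=\langle\operatorname{Re}\zeta\rangle$. Replacing $u$ by $-u$ if necessary, we may assume $\mu\geq0$. Then
\[
\|\mu-1\|=\big|\|\mu\|-\|\zeta\|\big|\leq\|\zeta-\mu\|,\qquad\text{so that}\qquad\|\zeta-1\|^2\leq12\mathcal E.
\]

Choose $Q_f\in\Z_3$ such that $\omega^{-Q_f}$ is a cube root of unity nearest to $u_f$. The angle between the two is at most $\pi/3$, and $h$ triples it. Therefore $|u_f-\omega^{-Q_f}|\leq|\zeta_f-1|$. If $e=ff'$ and $\sigma_e\neq Q_f+Q_{f'}$, then
\[
\sqrt3=|\omega^{-Q_f}-\omega^{-\sigma_e+Q_{f'}}|\leq|u_f-\omega^{-\sigma_e}\overline{u_{f'}}|+|\zeta_f-1|+|\zeta_{f'}-1|.
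\]
So the squares of the three terms on the right sum to at least $1$. Summing over these edges and using \eqref{eq:boundary}, we get $|\sigma|_*\leq\mathcal E+12\|\zeta-1\|^2\leq145\,\mathcal E$.
\end{proof}

Let $L$ be the least positive multiple of $4$ with $N^2\lambda^{L/2}\leq10^{-5}$. Then $L\leq C\log N$, and $N/L\geq g$ for large $g$. Let $\mathcal W$ be the set of closed walks
\[
\gamma=(f_0,e_1,f_1,\dots,e_L,f_L),\qquad e_i=f_{i-1}f_i,\quad f_L=f_0,
\]
in the dual graph of $X_0$. For $\gamma\in\mathcal W$ and $\sigma\in C_1(X_0;\Z_3)$ define
\[
\kappa_\gamma(\sigma)=\sum_{i=1}^L(-1)^i\sigma_{e_i}\in\Z_3,\qquad
D(\sigma)=\frac NL\,12^{-L}\,\#\{\gamma\in\mathcal W\mid\kappa_\gamma(\sigma)\neq0\}.
\]
If $\sigma$ is a boundary, the alternating sum telescopes to zero by \eqref{eq:boundary}, since $L$ is even. Thus each $\kappa_\gamma$ is a cocycle.

\begin{prop}[Separation by closed walks]\label{prop:walks}
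We have $D(\pm e)\leq1/3$ for every edge $e$ of $X_0$, and
\[
2D(\sigma)\geq10^{-4}(|\sigma|_*\wedge g)\qquad\text{for every }\sigma\in C_1(X_0;\Z_3).
\]
\end{prop}
\begin{proof}
\underline{Upper bound:}
Give each walk the weight $12^{-L}$ and let $e=ff'$. For fixed $i$, the walks with $e_i=e$ have total weight
\[
\tfrac2{12}P^{L-1}(f,f')\leq\tfrac16\big(N^{-1}+\lambda^{L-1}\big)\leq\tfrac1{3N}.
\]
Summing over $i$ gives $D(\pm e)\leq1/3$.

\underline{Lower bound:}
We may assume $|\sigma|_*\geq1$. Write $M=M_\sigma$. By symmetry $M^*$ is the entrywise conjugate of $M$, so expanding the traces gives
\[
\tr(M^*M)^{L/2}=12^{-L}\sum_{\gamma\in\mathcal W}\omega^{\kappa_\gamma(\sigma)},\qquad\tr P^L=12^{-L}\,\#\mathcal W.
\]
The first trace is real, and $1-\operatorname{Re}\omega^{\pm1}=3/2$. Hence
\[
2D(\sigma)=\frac{4N}{3L}\big(\tr P^L-\tr(M^*M)^{L/2}\big).
\]
As $L$ is even, $\tr P^L\geq1$. Since $M^*M$ is positive semidefinite and $M$ is dominated entrywise by $P$,
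\[
\tr(M^*M)^{L/2}\leq\|M\|^{L/2}\tr(M^*M)^{L/4}\leq\|M\|^{L/2}\tr P^{L/2}\leq\|M\|^{L/2}+N\lambda^{L/2}.
\]
Lemma~\ref{lem:round} and the inequality $1-e^{-s}\geq(s\wedge1)/2$ yield
\[
1-\|M\|^{L/2}\geq\frac12\Big(1\wedge\frac{L|\sigma|_*}{4000N}\Big).
\]
Altogether,
\[
2D(\sigma)\geq\frac23\Big(\frac NL\wedge\frac{|\sigma|_*}{4000}\Big)-10^{-5}\geq\frac{|\sigma|_*\wedge g}{6000}-10^{-5}\geq10^{-4}(|\sigma|_*\wedge g).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:network}]
Only (c) is left. Let $n=3\,\#\mathcal W\leq3N\cdot12^L\leq e^{Cg^2}$, and index the coordinates of $\ell_p^n$ by $(\gamma,j)\in\mathcal W\times\Z_3$. For $x\in V$ define
\[
\Phi(x)_{\gamma,j}=\begin{cases}\big(\tfrac NL12^{-L}\big)^{1/p}&\text{if }\kappa_\gamma(\sigma_x)=j,\\0&\text{otherwise}.\end{cases}
\]
This is well defined because the $\kappa_\gamma$ are cocycles, and
\[
\|\Phi(x)-\Phi(y)\|^p=2D(\sigma_y-\sigma_x).
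\]
By Proposition~\ref{prop:walks} and Lemma~\ref{lem:metric}, $\Phi$ is a $\tau_p$-placement. Finally, \eqref{eq:K} gives $\|\Phi(x)\|^p=\frac NL\tr P^L\leq N\leq K/g$.
\end{proof}

\section{The duality gap in high dimension}\label{sec:gap}
Let $(X,\Theta)$, $K$, $n$ and $\Phi$ be as in Theorem~\ref{thm:network}, and put $T_g=\Phi_\#\Theta$. The boundary of each face is mapped to a closed polygon with twelve sides of length at most $1$. Cone it off from one of its corners, and let $R_g$ be the sum of these cones. Then $R_g$ consists of at most $12K$ triangles with sides of length at most $6$, and
\begin{equation}\label{eq:upper}
\partial R_g=2T_g,\qquad\M(R_g)\leq CK.
\end{equation}

\subsection{Cycles of arbitrary dimension}
\begin{prop}[Gap of spaces containing $\ell_p^{n+k}$]\label{prop:gap}
Let $k\geq1$ and $p\in[1,2]$, and let $g$ be large. Suppose $\iota:\ell_p^{n+k}\to E$ is linear with $\|z\|/2\leq\|\iota z\|\leq\|z\|$. Then there is a nonzero polyhedral integral $k$-cycle $T$ in $E$ with
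\[
\AZ(T)\geq c\,I_p(g)\,\AZ(2T).
\]
\end{prop}
\begin{proof}
Let $\tau=\tau_p/2$ and $t_*=\tau(g/3)/3$, and fix $\Lambda>2t_*$. Let $S$ be the oriented boundary of the cube $[0,\Lambda]^k\subset\R^k$, and put $T=\iota_\#(T_g\times S)$. By \eqref{eq:upper} the chain $\iota_\#(R_g\times S)$ has boundary $2T$, so
\[
\AZ(2T)\leq CK\Lambda^{k-1}.
\]

Now let $U$ be integer rectifiable with $\partial U=T$. The first $k-1$ coordinates of the factor $\R^k$ define linear functionals of norm at most $2$ on the range of $\iota$. Extend them to $E$ by the Hahn--Banach theorem and slice $U$ by them. (For $k=1$ there is nothing to slice.) For almost every $y\in(0,\Lambda)^{k-1}$ the slice $U_y$ is an integral $2$-current with
\[
\pm\partial U_y=\iota_\#\big(T_g\times\{(y,0)\}\big)-\iota_\#\big(T_g\times\{(y,\Lambda)\}\big).
\]
The map $x\mapsto\iota(\Phi(x),y,0)$ is a $\tau$-placement, and the second cycle has distance at least $\Lambda/2>t_*$ from its image. Theorem~\ref{thm:friction}, Theorem~\ref{thm:network}(b) and Example~\ref{ex:power} give $\M(U_y)\geq cKI_p(g)$. Integrating over $y$, we obtain
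\[
\M(U)\geq cKI_p(g)\Lambda^{k-1}.
\]
In particular $T\neq0$, and the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:growth}]
Let the ambient dimension be $n'$. If $c$ is small and $n'$ is large, then $g=\lfloor c\sqrt{\log n'}\rfloor$ satisfies $e^{Cg^2}+k\leq n'$. Apply Proposition~\ref{prop:gap} to the coordinate inclusion into $\ell_p^{n'}$. It remains to note that $I_2(g)\geq c\log\log n'$, and that $I_p(g)\geq c(\log n')^{1/p-1/2}$ for $p<2$.
\end{proof}

\begin{rem}[Smooth curves]
For $k=1$ the cycle in $\R^n$ may be taken to be a single smooth embedded closed curve. Indeed, one can join its loops by thin bands, round the corners, and perturb into general position. This changes $T$ by the boundary of an integral current of arbitrarily small mass, so $\AZ(T)$ and $\AZ(2T)$ change arbitrarily little.
\end{rem}

\subsection{Infinite-dimensional spaces}
\begin{proof}[Proof of Theorem~\ref{thm:banach}]
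A finite-dimensional space is linearly isomorphic to some $\R^n$, and an isomorphism changes masses by a bounded factor. So its gap is finite by \eqref{eq:known}. If $\dim E=\infty$, Dvoretzky's theorem allows us to apply Proposition~\ref{prop:gap} with $p=2$ and arbitrarily large $g$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lift}]
Take $p=2$ and fix a unit vector $z_0\in E$. For $j\geq1$ choose a large $g_j$ with $\log g_j\geq j4^j$, and let $K_j$ be the corresponding number of faces. Map $R_{g_j}$ and $T_{g_j}$ into $E$ by Dvoretzky's theorem, scale them by $r_j=2^{-j}K_j^{-1/2}$, and translate them by $2^{-j}z_0$. Call the results $R^j$ and $T^j$. By \eqref{eq:upper},
\[
\partial R^j=2T^j,\qquad\M(R^j)\leq C4^{-j}.
\]

Before scaling, the chain lies in the ball of radius $\sqrt{K_j/g_j}$ about the origin. The number $t_*$ belonging to $\tau_2/2$ is at most $\sqrt{g_j}\leq\sqrt{K_j/g_j}$. Hence, for large $g_j$, the closed $r_jt_*$-neighbourhood of the scaled vertices and the chain $R^j$ both lie in the ball of radius $2^{-j}/10$ about $2^{-j}z_0$. These closed balls are pairwise disjoint and accumulate only at $0$. So $R=\sum_jR^j$ is integer rectifiable with finite mass and compact support.

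The partial sums converge in mass. Therefore $\partial R$ is the flat limit of the cycles $2(T^1+\dots+T^j)$, which proves (a).

Suppose that $\partial R=2\partial U$ with $U$ integer rectifiable. For each $j$, the current $\partial U-T^j=\frac12\partial(R-R^j)$ is supported in a compact set disjoint from the $j$-th ball. After undoing the scaling, Theorem~\ref{thm:friction} and Example~\ref{ex:power} apply and give
\[
\M(U)\geq c\,r_j^2K_j\log g_j\geq cj.
\]
This holds for every $j$, which is impossible. So (b) holds.

Finally, suppose that $\partial R=2(Y+\partial Z)$ with $Y,Z$ integer rectifiable. Then $\partial Y=0$. By the isoperimetric inequality in Banach spaces \cite{We}, $Y=\partial Z'$ for an integral current $Z'$. Thus $U=Z+Z'$ contradicts (b), which proves (c).
\end{proof}

\end{document}
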